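\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
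\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}

\title[Random walks on homogeneous spaces]{Rapid mixing for random walks on homogeneous spaces of arbitrary Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be any connected Lie group. We show that almost every random walk generated by at least $\dim G+2$ translations is rapid mixing on every lattice quotient $G/\Gamma$. This answers, for all such spaces, Dolgopyat's question on the prevalence of rapid mixing. The result comes from an explicit criterion: Zariski density, together with a Diophantine condition on the abelianization of $G$. We also construct a nilmanifold on which almost no symmetric walk with two generators is rapid mixing.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected Lie group, $\Gamma$ a lattice in $G$, and $\mu$ the invariant probability measure on $M=G/\Gamma$. The space $M$ need not be compact. A finite set $F=\{g_1,\dots,g_m\}\subset G$ and positive weights $p_i$ with sum one define a Markov chain on $M$, which jumps from $x$ to $g_ix$ with probability $p_i$. Its transition operator is
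\[
\cL f(x)=\sum_{i=1}^m p_if(g_ix).
\]
We fix a Euclidean norm on the Lie algebra $\g$ and let $\g$ act on $M$ by vector fields. We write $\|f\|$ for the norm in $L^2(\mu)$, and $\|f\|_r$ for the supremum of $\|X_1\cdots X_kf\|$ over $0\le k\le r$ and unit vectors $X_i\in\g$.

\begin{definition}
The walk is \emph{rapid mixing} if for each $q$ one can find $C$ and $r$ such that $|\langle\cL^nf,f'\rangle|\le Cn^{-q}\|f\|_r\|f'\|_r$ for all $n\ge1$ and all $f,f'$ of zero mean.
\end{definition}

Since $\|\cdot\|_r$ is dominated by the $C^r$ norm, this implies the usual formulation for $C^r$ observables. We shall in fact establish a stronger property: for some $\alpha>0$,
\begin{equation}\label{main}
\|\cL^nf\|\le C_r\,n^{-\alpha r}\|f\|_r\qquad\text{for all integers $n,r\ge1$ and all $f$ of zero mean.}
\end{equation}

Dolgopyat \cite{D02} studied rapid mixing for compact groups and asked how prevalent it is for random walks on homogeneous spaces. Dolgopyat, Durham and Kim \cite{DDK} gave a partial answer. On a nilmanifold of step $s$ they proved rapid mixing for almost every walk with at least $\max(s,2)$ generators. At the opposite extreme, for semisimple groups with finite center and no compact factors, Zariski dense walks have a spectral gap by the work of Shalom \cite{Sh}. These results leave out most homogeneous spaces, beginning with the three-dimensional Sol manifolds. Our main theorem makes no assumption on $G$ or $\Gamma$.

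\begin{lettertheorem}\label{ThA}
For every connected Lie group $G$ there is $m_G\le\dim G+2$ such that, for $m\ge m_G$, Haar almost every $(g_1,\dots,g_m)\in G^m$ has the following property. For every lattice $\Gamma\subset G$, every finitely supported random walk whose support contains $g_1,\dots,g_m$ satisfies \eqref{main} on $G/\Gamma$. In particular it is rapid mixing.
\end{lettertheorem}

Symmetric walks and walks with drift are thus both covered. One can take for $m_G$ the larger of $\dim(\g/[\g,\g])+2$ and the least number of generators of $\g$. The set of full measure is described by two explicit conditions. For these we assume that $G$ is simply connected, which we can always arrange by passing to the universal cover.

\begin{definition}
A subgroup $H\subset G$ is \emph{Zariski dense} if $\Ad H$ and $\Ad G$ have the same Zariski closure. The set $F$ is \emph{Diophantine} if there are $c,\tau>0$ such that
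\begin{equation}\label{dioph}
\max_{i,j}\ \dist\big(\chi(g_i)-\chi(g_j),\Z\big)\ge c|\chi|^{-\tau}
\end{equation}
for every continuous homomorphism $\chi:G\to\R$ with $|\chi|\ge1$. Here $|\chi|$ is the norm of the differential of $\chi$.
\end{definition}

\begin{lettertheorem}\label{ThB}
Let $G$ be simply connected. If $F$ is Diophantine and generates a Zariski dense subgroup, then \eqref{main} holds for all positive weights and all lattices $\Gamma$. The exponent $\alpha$ depends only on $G$ and $\tau$.
\end{lettertheorem}

When $G$ is perfect, \eqref{dioph} is vacuous, so \emph{every} Zariski dense walk is rapid mixing. In general only the value of $\alpha$ in \eqref{main} can be improved. Indeed, if $M$ has a torus factor, Dirichlet's theorem provides characters $\chi$ on which $\cL$ has an eigenvalue of modulus at least $1-C|\chi|^{-c}$. Estimate \eqref{main} also yields the Central Limit Theorem (Appendix \ref{AppCLT}). It is an $L^2$ estimate, and we do not treat equidistribution from a prescribed starting point, as studied in \cite{BQ,BH}.

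The authors of \cite{DDK} expect two generators to suffice on every nilmanifold, and they give a Lie algebra of step 4 for which their proof breaks down. We show that the identity behind their example can be a real obstruction. In particular, Theorem \ref{ThA} is false with $m_G=2$.

\begin{lettertheorem}\label{ThC}
There is a compact nilmanifold $M=G/\Gamma$ of step $4$ with the following property. For almost every $(g_1,g_2)\in G^2$ there are a zero mean function $f\in C^\infty(M)$ and $q>0$ such that every finitely supported walk with steps in the group generated by $g_1,g_2$ satisfies $\|\cL^nf\|\ge cn^{-q}$ for some $c>0$. Hence none of these walks satisfies \eqref{main}, and none of the symmetric ones is rapid mixing.
\end{lettertheorem}

Theorem \ref{ThC} does not decide whether the correlations of nonsymmetric walks with two generators decay rapidly.

The proof in \cite{DDK} uses pairs of words whose quotient acts by a scalar on a piece of $L^2(M)$. In general $F$ generates a free group and such words are not available. Moreover, the derivatives of $\cL^nf$ may grow exponentially. We argue instead that slow decay makes some $\cL^lf$ almost invariant, and we exclude this separately on three parts of $L^2(M)$. For the noncompact semisimple directions we prove a Poincar\'e inequality which is valid in every unitary representation. For the solvable directions of exponential growth we build an average of short words which nearly annihilates \emph{all} translates of a smooth function, however distorted they are. For the directions of polynomial growth we split $f$ into pieces, each of which decays on its own time scale.

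Section \ref{sec:prelim} collects the structure theory that we need. Section \ref{sec:reduction} reduces Theorem \ref{ThB} to three propositions. Section \ref{sec:words} constructs short words, and Sections \ref{sec:ss}--\ref{sec:poly} prove the propositions. Theorems \ref{ThA} and \ref{ThC} are proved in Section \ref{sec:generic}.

\section{Preliminaries on homogeneous spaces}\label{sec:prelim}

Until Section \ref{sec:generic}, $G$ is simply connected. Its connected normal subgroups are then closed, and both they and the corresponding quotients are simply connected. Gothic letters denote Lie algebras, and groups carry left invariant Riemannian metrics. Positive constants $C,c$ may change from line to line.

Let $\cH\subset L^2(M)$ be the space of zero mean functions, and put $\pi(g)f(x)=f(g^{-1}x)$. We write $\pi(\nu)=\int\pi(g)\,d\nu(g)$, and $\cH^V$ for the space of vectors fixed by a subgroup $V$. By density it is enough to prove our estimates for smooth vectors $f$.

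\subsection{Structure of $G$}
Take a Levi decomposition $G=(S\times K)\ltimes R$. Here $R$ is the radical, $K$ is compact semisimple, and $S$ is semisimple without compact factors. Let $N$ be the nilradical, and let $P=KR$, an amenable normal subgroup.

Let $\fu\subset\fn$ be the subalgebra generated by $[\fs,\fr]$. The algebra $\g$ is the sum of $[\fs,\fr]$, $\fs$ and the centralizer of $\fs$, and the last two normalize $[\fs,\fr]$. So $\fu$ is an ideal, $SU$ is the normal closure of $S$, and
\[
G/U=S\times Q,\qquad Q:=P/U .
\]

On a composition factor of the $P$-module $\fp$ the ideal $[\fp,\fr]$ acts trivially. So $R$ acts there by real or complex scalars commuting with $K$. Hence $P$ acts by similarities, with ratio $e^{\beta}$ for a homomorphism $\beta:P\to\R$. Let $\Phi$ be the finite set of nonzero $\beta$ that occur; we call them \emph{weights}. An element $x\in P$ is \emph{regular} if $\beta(x)\ne0$ for all $\beta\in\Phi$.

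Let $\fp^h(x)\subset\fn$ be the sum of the generalized eigenspaces of $\Ad x$ on $\fp$ for eigenvalues off the unit circle. The other generalized eigenspaces normalize $\fp^h(x)$, so the subalgebra $\fe$ generated by $\fp^h(x)$ is an ideal of $\fp$. We take $x$ regular. Then $\fe$ is the smallest ideal for which $\fp/\fe$ has no weights, so it is independent of $x$ and is an ideal of $\g$. The group $E$ is the exponential radical of $P$. We put
\[
\fe_1=\fe,\qquad \fe_{j+1}=[\fn,\fe_j].
\]
These are ideals of $\g$, and the groups $E_j/E_{j+1}$ are abelian.

\subsection{Lattices}
We use two known facts.
\begin{enumerate}
\item[(L1)] (Bekka--Cornulier \cite{BC}.) There are a compact set $B\subset G$ and $c>0$ such that $\max_{g\in B}\|\pi(g)u-u\|\ge c\|u\|$ for all $u\in\cH$.
\item[(L2)] (Auslander, Wang, Mostow; see \cite{Ge}.) The image of $\Gamma$ in $G/P$ is a lattice, and $\Lambda=\Gamma\cap P$ is a cocompact lattice in $P$. If $K_0$ is the product of the simple factors of $K$ that centralize $R$, then $\Lambda'=\Gamma\cap K_0N$ is a lattice in $K_0N=K_0\times N$.
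\end{enumerate}
The projection of $\Lambda'$ to $N$ is a lattice normalized by $\Lambda$. It defines a rational structure on $\fn$, and $\Ad\Lambda$ preserves a lattice of rational vectors (see \cite[Chapter 5]{CG}). Let $\bar\fe_j$ be the smallest rational subspace containing $\fe_j$. It is a $\Lambda$-invariant ideal of $\fn$, though not always an ideal of $\g$. We have $\bar\fe_{j+1}=[\fn,\bar\fe_j]$, because both $[\fn,\bar\fe_j]$ and $\{X\in\fn:[\fn,X]\subset\bar\fe_{j+1}\}$ are rational.

\begin{lemma}\label{lem:rational}
The group $\Lambda\cap\bar E_j$ is a lattice in $\bar E_j$, and $E_j(\Lambda\cap\bar E_j)$ is dense in $\bar E_j$.
\end{lemma}

\begin{proof}
The projection $\Lambda'\to N$ has finite kernel, so $\Lambda'$ is virtually nilpotent. The closure of its projection to $K_0$ therefore has a torus $\mathbb T$ as identity component. Since $\Lambda$ is cocompact, it contains a regular element $\gamma$. This element normalizes $\mathbb T$, and after passing to a power it centralizes $\mathbb T$.

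The group $\Lambda''=\Lambda'\cap\mathbb TN$ has finite index in $\Lambda'$, and both $[\Lambda'',\Lambda'']$ and $[\gamma,\Lambda'']$ lie in $\Lambda\cap N$. Let $N_0$ be the connected subgroup of $N$ in which $\Lambda\cap N$ is a lattice. Then $\fn_0$ is rational and contains $[\fn,\fn]+(\Ad\gamma-1)\fn$. So it contains $\fp^h(\gamma)$, and hence $\bar\fe_1$. Thus $\bar E_j$ is a rational subgroup of $N_0$, which gives the first claim. The identity component of the closure of $E_j(\Lambda\cap\bar E_j)$ is rational and contains $E_j$, which gives the second.
\end{proof}

\subsection{Sublevel sets}
Let $\mathcal P$ be a finite dimensional space of real analytic functions on a connected Lie group. Let $B$ be a compact set with nonempty interior. Then $\sup_B|\cdot|$ is a norm on $\mathcal P$, so it controls the $C^1$ norm on any compact set. Moreover, there are $C>0$ and $0<\kappa\le1$ such that
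\begin{equation}\label{remez}
\operatorname{vol}\{x\in B:\ |D(x)|\le\delta\sup\nolimits_B|D|\}\le C\delta^\kappa\qquad(0\ne D\in\mathcal P,\ \delta>0).
\end{equation}
This follows from \cite[Proposition 3.4]{KM} and a finite covering of $B$.

\section{Almost invariant vectors and mixing}\label{sec:reduction}

Let $F$ be as in Theorem \ref{ThB}. Put $\Sigma=FF^{-1}$, let $H$ be the group generated by $\Sigma$, and let $H_Q$ be its projection to $Q$. We denote by $|h|$ the word length with respect to $\Sigma$ or its image. Since $\cL$ is a contraction, we may replace it by a power. By Lemma \ref{lem:dense} below, we may therefore assume in this section and in Sections \ref{sec:ss}--\ref{sec:poly} that
\begin{equation}\label{standing}
H\text{ is Zariski dense in }G,\qquad H_Q\text{ is dense in }Q.
\end{equation}
For a vector $u$ in any unitary representation of $G$ we set
\[
\eps(u)=\max_{s\in\Sigma}\|\pi(s)u-u\|.
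\]
Since $\cL=\sum p_i\pi(g_i^{-1})$, we have
\begin{equation}\label{energy}
\|u\|^2-\|\cL u\|^2=\sum_{i<j}p_ip_j\|\pi(g_ig_j^{-1})u-u\|^2\ge c\,\eps(u)^2 .
\end{equation}
As in Nash's method for heat kernel bounds, this gives a dichotomy.

\begin{lemma}\label{lem:nash}
Let $f\in\cH$ and $n\ge1$. Either $\|\cL^nf\|\le e^{-cn^{1/3}}\|f\|$, or there is $l<n$ such that $u=\cL^lf$ satisfies $\eps(u)\le n^{-1/3}\|u\|$.
\end{lemma}

\begin{proof}
If there is no such $l$, then by \eqref{energy} each of the $n$ steps multiplies the squared norm by at most $1-cn^{-2/3}$.
\end{proof}

Let $\cH_0=\cH^{UE}$, and let $\cH_j=\cH^{UE_{j+1}}\ominus\cH^{UE_j}$ for $j\ge1$. This gives a finite decomposition into $G$-invariant subspaces,
\begin{equation}\label{decomp}
\cH=(\cH^U)^\perp\oplus\bigoplus_{j\ge1}\cH_j\oplus\cH_0 .
\end{equation}
The next three propositions correspond to its three parts.

\begin{proposition}\label{prop:ss}
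Let $B\subset S$ be compact. There is $C$ such that, in every unitary representation of $G$,
\begin{enumerate}
\item[(a)] the distance from any vector $u$ to the space of $U$-fixed vectors is at most $C\eps(u)$;
\item[(b)] if $u$ is $U$-fixed, then $\|\pi(x)u-u\|\le C\eps(u)$ for all $x\in B$.
\end{enumerate}
\end{proposition}

Applying (b) to the $S$-components of the elements of $\Sigma$, we obtain
\begin{equation}\label{wordbound}
\|\pi(h)u-u\|\le C|h|\,\eps(u)\qquad(h\in H_Q,\ u\in\cH^U).
\end{equation}

\begin{proposition}\label{prop:exp}
If $j\ge1$ and $f\in\cH_j$, then $\|\cL^nf\|\le C_qn^{-q}\|f\|_1$ for every $q$.
\end{proposition}

\begin{proposition}\label{prop:poly}
There is $\alpha=\alpha(G,\tau)>0$ such that \eqref{main} holds for all $f\in\cH_0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{ThB}]
The projections in \eqref{decomp} commute with $\pi$, so they do not increase $\|\cdot\|_r$. By \eqref{energy} and Proposition \ref{prop:ss}(a), the norm of $\cL$ on $(\cH^U)^\perp$ is less than one. Propositions \ref{prop:exp} and \ref{prop:poly} deal with the other summands.
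\end{proof}

Only Proposition \ref{prop:exp} uses any property of $\cH$ other than (L1). If $G$ is perfect or has polynomial growth, then $E\subset U$ and that proposition is not needed. For such groups Theorem \ref{ThB} therefore holds in every unitary representation without almost invariant vectors.

\section{Short words}\label{sec:words}

\subsection{Density}
We begin with the abelianization $G^{ab}\simeq\R^k$.

\begin{lemma}\label{lem:ab}
There is $A=A(k,\tau)$ such that, for $0<\rho<1$, every point of a given compact subset of $G^{ab}$ is within $\rho$ of the image of some $h\in H$ with $|h|\le C\rho^{-A}$.
\end{lemma}

\begin{proof}
By \eqref{dioph} the image of $\Sigma$ spans $\R^k$. Choose a basis from this image, and pass to the quotient torus by the lattice it generates. Let $\nu$ be the image of the uniform measure on $\Sigma$. Since $1\in\Sigma$, \eqref{dioph} gives $|\hat\nu(\chi)|\le1-c|\chi|^{-2\tau}$ for all nontrivial characters. (If $|\chi|<1$, apply \eqref{dioph} to a multiple of $\chi$.)

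Let $\varphi\ge0$ be a standard bump function of integral one on a ball of radius $\rho$, so that $|\hat\varphi(\chi)|\le C\min(1,(\rho|\chi|)^{-k-1})$. Expand $\int\varphi\,d\nu^{*n}-1$ in a Fourier series. The frequencies $|\chi|>\rho^{-k-2}$ contribute $O(\rho)$. The others contribute $o(1)$ as $\rho\to0$, if $n=\lceil\rho^{-A}\rceil$ and $A>2\tau(k+2)$. So $\nu^{*n}$ charges every ball of radius $\rho$. To return from the torus to $\R^k$, add $O(n)$ basis vectors.
\end{proof}

\begin{lemma}\label{lem:dense}
After $F$ is replaced by $F^l$ for a suitable $l$, \eqref{standing} holds.
\end{lemma}

\begin{proof}
Let $H_l$ be generated by $F^l(F^l)^{-1}$. This set contains $\Sigma$, so $F^l$ is still Diophantine. We have $H_l\cup gH_lg^{-1}\subset H_{l+1}$ for $g\in F$. Let $Z_l\subset Z$ be the Zariski closures of $\Ad H_l$ and $\Ad G$.

The identity components of the $Z_l$ stabilize to a group $Z'$. It is normalized by $\Ad F$, hence by $Z$. For large $l$, the groups $Z_l/Z'$ are finite subgroups of the finitely generated linear group generated by $F$ in $Z/Z'$. By Selberg's lemma their orders are bounded. So $Z_l$ stabilizes, again to a normal subgroup. All elements of $F$ have the same image in $Z/Z_l$, which is therefore abelian. The map $G\to Z/Z_l$ factors through $G^{ab}$, where $H_l$ is dense by Lemma \ref{lem:ab}. So this map is trivial and $Z_l=Z$.

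Now rename $H_l$ as $H$. By Zariski density, the identity component of the closure of $H_Q$ is normal in $Q$. Let $Q'$ be the quotient of $Q$ by this component, and let $H'$ be the image of $H$. We must show that $Q'$ is trivial. The group $H'$ is discrete in an amenable group, hence amenable. By the Tits alternative and Zariski density, $Q'$ is solvable.

The discrete subgroup $[H',H']$ of the nilpotent group $[Q',Q']$ is a cocompact lattice in a unique connected subgroup $N'$ of $[Q',Q']$. By Zariski density $N'$ is normal. The image of $H'$ in $Q''=Q'/N'$ is discrete, abelian and Zariski dense. So $\Ad Q''$ is abelian, and commutators in $Q''$ depend only on classes in the abelianization. As $H'$ is dense in the abelianization, $Q''$ is abelian. The image of $H'$ is then both dense and discrete, so $Q''$ is trivial. Thus the solvable group $Q'$ equals $[Q',Q']$ and is trivial.
\end{proof}

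\subsection{Approximation along the lower central series}
Let $Q_1=Q$ and $Q_{i+1}=[Q,Q_i]$, and let $Q_\infty$ be the term at which this series stabilizes. Part (a) below adapts the commutator recursion of Solovay and Kitaev (see \cite{Ku}). Related recursions are used for compact groups in \cite{D02,Va}.

\begin{proposition}\label{prop:words}
Assume \eqref{standing}, and let $0<\rho<1$.
\begin{enumerate}
\item[(a)] For every $\eta>0$, each point of a given compact subset of $Q_\infty$ is within $\rho$ of some $h\in H_Q\cap Q_\infty$ with $|h|\le C_\eta\rho^{-\eta}$.
\item[(b)] Each point of a given compact subset of $Q_i$ is within $\rho$ of some $h\in H_Q\cap Q_i$ with $|h|\le C\rho^{-A}$.
\end{enumerate}
The same holds in any quotient of $Q$ by a connected normal subgroup.
\end{proposition}

\begin{proof}
We use only the density of $H_Q$ and Lemma \ref{lem:ab}, and both pass to quotients. Since $Q_i$ is generated by $i$-fold commutators, $H_Q\cap Q_i$ is dense in $Q_i$.

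(a) Let $B$ be a compact neighborhood of $1$ in $Q_\infty$. Let $L(\rho)<\infty$ be the word length needed to approximate all points of $B$ within $\rho$ by elements of $H_Q\cap Q_\infty$. Take a basis $Y_1,\dots,Y_d$ of $\fq$ and a small $\delta>0$. Choose $h_l\in H_Q$ within $\delta^2$ of $\exp(\delta Y_l)$, and define
\[
J:Q_\infty^d\to Q_\infty,\qquad J(x)=[h_1,x_1]\cdots[h_d,x_d].
\]
This map would be constant if all $h_l$ were equal to $1$. Hence its derivative is at most $C_1\delta$ on the unit neighborhood of $B^d$ (for the maximum metric), with $C_1$ independent of $\delta$. Its derivative at the identity is $(X_l)\mapsto\delta\sum[Y_l,X_l]+O(\delta^2)$. This is onto for small $\delta$, because $[\fq,\fq_\infty]=\fq_\infty$.

So $B$ is covered by finitely many sets $hJ(B^d)$ with $h\in H_Q\cap Q_\infty$. Approximating the arguments of $J$ gives
\[
L(C_1\delta\rho)\le2d\,L(\rho)+C_\delta .
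\]
Choose $\delta$ with $(C_1\delta)^{-\eta}>2d$ and iterate.

(b) We first show that the elements in Lemma \ref{lem:ab} can be chosen bounded in $Q$. By the Steinitz rearrangement lemma, we can order the letters $s_1,s_2,\dots$ of such a word so that all partial products project to a fixed compact set $D\subset Q/Q_2$. By density there is a bounded open set $O\ni1$ such that $O(H_Q\cap Q_2)$ contains the preimage of $D$. By compactness there is a finite set $\Sigma'\subset H_Q\cap Q_2$ with the following property: each point of $\overline O\Sigma$ lying over $D$ is moved into $O$ by right multiplication by some element of $\Sigma'$. Insert such an element after each letter. The new word lies in $O$, has the same image in $Q/Q_2$, and is longer by a bounded factor.

Now use downward induction on $i$, starting from (a). Commutators induce a multilinear map $(Q/Q_2)^i\to Q_i/Q_{i+1}$ whose image spans the target. So a bounded $x\in Q_i$ is congruent modulo $Q_{i+1}$ to a product of boundedly many $i$-fold commutators of bounded elements. Replace these elements by the bounded approximations just found. We get $x=hzy$, where $h\in H_Q\cap Q_i$ has length $O(\rho^{-A})$, $z\in Q_{i+1}$ is bounded, and $y\in Q_i$ is $O(\rho)$-close to $1$. It remains to apply the inductive hypothesis to $z$.
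\end{proof}

\section{Noncompact semisimple factors}\label{sec:ss}

In this section we prove Proposition \ref{prop:ss}. We may assume that all Hilbert spaces are separable.

\begin{lemma}\label{lem:nomeasure}
Let $\fv$ be an ideal of $\g$ such that $SU$ fixes no nonzero vector of $\fv^*$. Then $H$ preserves no probability measure on $\mathbb P(\fv^*)$.
\end{lemma}

\begin{proof}
The stabilizer of a probability measure on a real projective space is algebraic \cite[Theorem 3.2.4]{Zi}. So an $H$-invariant measure is $G$-invariant. By Poincar\'e recurrence, every unipotent one-parameter subgroup fixes the support of the measure pointwise. Such subgroups generate $SU$, a contradiction.
\end{proof}

The first case in the next proof is Burger's argument for relative property (T) \cite{Bu}. The second removes a central character by passing to a tensor square. Tensor powers play a similar role in \cite{BG}.

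\begin{proof}[Proof of Proposition \ref{prop:ss}(a)]
We use only the Zariski density of $H$, and argue by induction on $\dim U$. Let $\fv$ be a minimal nonzero ideal of $\g$ inside the center of $\fu$. The inductive hypothesis for $G/V$ deals with the $V$-fixed component of $u$. So assume that $\pi$ has no nonzero $V$-fixed vector and that $\|u\|=1$. We must show that $\eps(u)\ge c$. Since $\fv^*$ is irreducible and $SU$ is normal, there are two cases.

Suppose that $SU$ fixes no nonzero vector of $\fv^*$. The spectral measure of $u$ for $V$ projects to a probability measure on $\mathbb P(\fv^*)$. Each $s\in\Sigma$ moves this measure by at most $2\eps(u)$ in total variation. Lemma \ref{lem:nomeasure} and weak compactness give $\eps(u)\ge c$.

Suppose instead that $SU$ centralizes $V$. The $\fs$-module $\fu/[\fu,\fu]$ is a quotient of $[\fs,\fr]$, so it has no nonzero invariants. Hence $V\subset[U,U]$. Disintegrate the Hilbert space as $\int^\oplus\cH_\chi$ over the characters of $V$. The commutant of $\pi(V)$ is $\mathcal M=\int^\oplus B(\cH_\chi)$, and $G/V$ acts on it by conjugation.

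This action is implemented by a unitary representation of $G/V$ on the standard form $L^2(\mathcal M)$, which consists of fields of Hilbert--Schmidt operators \cite{Ha}. Let $\xi\in L^2(\mathcal M)$ be the positive unit vector representing the state $\langle\,\cdot\,u,u\rangle$. The Powers--St\o rmer inequality gives $\eps(\xi)^2\le2\eps(u)$. If $\eps(u)$ is small, the inductive hypothesis provides a nonzero $U$-fixed vector in $L^2(\mathcal M)$, and hence a $U$-invariant normal state on $\mathcal M$.

This state is a nonzero field of trace class operators commuting with $U$. Their eigenspaces give finite dimensional representations of $U$ inside $\cH_\chi$, for a set of $\chi$ of positive measure. Since $U$ is connected and nilpotent, these representations are trivial on $[U,U]\supset V$. So $\pi$ has a nonzero $V$-fixed vector, a contradiction.
\end{proof}

For part (b) we use the exact sequence of $C^*$-algebras
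\begin{equation}\label{psido}
0\to C^*(S)\to\Psi\to C(\mathbb S)\to0
\end{equation}
from \cite[Theorem 3.5]{DS}. Here $C^*(S)$ is the full group $C^*$-algebra, and $\mathbb S$ is the sphere of rays in $\fs^*$. The algebra $\Psi$ is the closure, among the multipliers of $C^*(S)$, of the compactly supported pseudodifferential convolution operators of order zero. The last map is the principal symbol. It carries conjugation by $S$ to the coadjoint action. Symbols are also used in \cite{DD} to obtain essential spectral gaps for random diffeomorphisms.

\begin{proof}[Proof of Proposition \ref{prop:ss}(b)]
We may assume that $G=S\times Q$. By Lemma \ref{lem:nomeasure}, $H$ preserves no probability measure on $\mathbb S$. By the Hahn--Banach theorem there are real functions $\varphi_s\in C(\mathbb S)$ with $\sum_{s\in\Sigma}(\varphi_s\circ s-\varphi_s)\ge3$. Lift them to self-adjoint elements $A_s\in\Psi$. By \eqref{psido},
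\[
\sum_{s\in\Sigma}(s^{-1}A_ss-A_s)\ge3-b
\]
for some self-adjoint $b\in C^*(S)$. Only the $S$-component of $s$ matters here, since $Q$ commutes with $S$. Choose $\phi\in C_c(S)$ within distance $1$ of $b$. Then every unit vector $w$ in every unitary representation $\pi'$ of $G$ satisfies
\begin{equation}\label{LY}
2\le|\langle\pi'(\phi)w,w\rangle|+C_0\,\eps(w).
\end{equation}

Let $\|u\|=1$ and take any small $\eps>\eps(u)$. (If $\eps(u)$ is not small there is nothing to prove.) Put $\psi(x)=|\langle\pi(x)u,u\rangle|$ and $n=\lfloor(2C_0^2\eps^2)^{-1}\rfloor$. The vector $w=(u\otimes\bar u)^{\otimes n}$ has matrix coefficient $\psi^{2n}$, which is at least $1-n\eps^2$ on $\Sigma$. So $C_0\eps(w)\le1$, and \eqref{LY} gives $\int_S|\phi|\psi^{2n}\ge1$. Hence $\psi^{2n}\ge c$ on a set $Y\subset\operatorname{supp}\phi$ of Haar measure at least $c$.

Consider the continuous function
\[
\delta(x)=\min_{|z|=1}\|\pi(x)u-zu\|=\sqrt{2-2\psi(x)} .
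\]
It is symmetric and subadditive, and $\delta\le Cn^{-1/2}\le C_1\eps$ on $Y$. If $|\delta(x)-\delta(x')|>2C_1\eps$, then $xY$ and $x'Y$ are disjoint. Let $B'$ be a connected compact neighborhood of $1$ in $S$. Only boundedly many sets $xY$ with $x\in B'$ can be pairwise disjoint, while $\delta(B')$ is an interval containing $0$. Therefore $\delta\le C\eps$ on $B'$.

Finally, $\|\pi([x,y])u-u\|\le2\delta(x)+2\delta(y)$. As $S$ is semisimple, every element of $B$ is a product of boundedly many commutators of elements of $B'$.
\end{proof}

\section{The exponential radical}\label{sec:exp}

In this section we prove Proposition \ref{prop:exp}. The main step is Lemma \ref{lem:key}, a uniform decay estimate in the spirit of the Howe--Moore theorem \cite{HM}.

Let $d=\dim P$, and let $P_\infty$ be the preimage of $Q_\infty$ in $P$. All weights vanish on $P_\infty$. Since $P/P_\infty$ is nilpotent, $P_\infty$ contains $E$. Fix a compact symmetric neighborhood $B$ of $1$ in $P$ with $P=B\Lambda$, and put $B_\infty=B\cap P_\infty$. Call $a\in P$ \emph{$t$-regular} if $|\beta(a)|\ge\log t$ for all $\beta\in\Phi$. Throughout this section the constants do not depend on $a$.

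\subsection{An adapted convex body}
For $a\in P$ put $\Omega=B\cup a^{-1}B_\infty a$, and define a symmetric convex body in $\fp$ by
\[
\cE=\operatorname{conv}\{\Ad(w)Y:\ w\in\Omega^{2d},\ Y\in\fp,\ |Y|\le1\}.
\]
Let $\cA\subset\operatorname{End}(\fp)$ be the linear span of $\Ad P$. It is an algebra containing $\ad\fp$. By analyticity it is spanned by $\Ad B$.

\begin{lemma}\label{lem:body}
(a) We have $\Ad(\omega)\cE\subset C\cE$ for $\omega\in\Omega$, and $T\cE\subset C|T|\,\cE$ for $T\in\cA$.

(b) If $X\in\fe$ and $|X|\le1$, then $\Ad(a^{-1})X\in(C\cE\cap\fe)+\fe_2$.
\end{lemma}

\begin{proof}
(a) Let $\mathcal I\subset\cA$ be the ideal of elements acting as zero on all composition factors of $\fp$. Then $\mathcal I^d=0$. The group $P_\infty$ acts on these factors by isometries, so the image of $\Ad\Omega$ in $\cA/\mathcal I$ is bounded. Thus each $\Ad\omega$ is the sum of a bounded element of $\cA$ and an element of $\mathcal I$.

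Let $\mathcal C_k$ be the convex hull of $\pm\Ad(\Omega^k)$. Bounded elements of $\cA$ lie in $C\mathcal C_1$, hence so do the summands from $\mathcal I$. Expand a product of $2d+1$ elements of $\Ad\Omega$. A nonzero term has at most $d-1$ factors from $\mathcal I$. Its other factors merge into at most $d$ bounded elements. So $\mathcal C_{2d+1}\subset C\mathcal C_{2d}$, which is the first claim. The second follows because $\Ad B$ spans $\cA$.

(b) We may assume that $X$ is so small that $\exp(zX)\in B_\infty$ for $|z|\le1$. Put $X'=\Ad(a^{-1})X$, and fix a unit vector $Y$ with $\exp Y$ regular. The polynomial $z\mapsto\Ad(\exp zX')Y$ has degree less than $d$ and maps $[-1,1]$ into $\cE$. Looking at its linear term, we get $[Y,X']\in C\cE\cap\fe$.

The space $\fp^h(\exp Y)$ maps onto $\fe/\fe_2$, so $\ad Y$ is invertible on $\fe/\fe_2$. Its inverse is induced by a polynomial in $\ad Y$. Apply this polynomial to $[Y,X']$ and use (a).
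\end{proof}

\subsection{Frequencies}
On $\cH_j$ the group $E_j$ acts through the abelian group $E_j/E_{j+1}$. So each $f\in\cH_j$ has a spectral measure $\mathsf m_f$ on $(\fe_j/\fe_{j+1})^*$. Put
\[
|\xi|_\cE=\max_{X\in\cE\cap\fe_j}|\xi(X)|.
\]
The next lemma is the only place where the arithmetic of $\Gamma$ enters. It uses Liouville's inequality in the same way as Katznelson's lemma \cite{Ka}.

\begin{lemma}\label{lem:freq}
If $a$ is $t$-regular, $t\ge1$, and $f\in\cH_j$, then $\mathsf m_f\{|\xi|_\cE\le t^{1/2}\}\le Ct^{-c}\|f\|_1^2$.
\end{lemma}

\begin{proof}
We may assume that $t$ is large.

\emph{Step 1: reduction to $P/\Lambda$.} Let $\mathcal F\subset S$ be a fundamental domain for the image of $\Gamma$ in $G/P\simeq S$. The map $(s,y)\mapsto sy$ identifies $\mathcal F\times P/\Lambda$ with $M$ as a measure space. Since $[S,P]\subset U$, the resulting embedding $\cH^U\to L^2(\mathcal F;L^2(P/\Lambda))$ is $P$-equivariant. So it suffices to treat $f\in L^2(P/\Lambda)^{E_{j+1}}\ominus L^2(P/\Lambda)^{E_j}$, using only derivatives along $\fp$.

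\emph{Step 2: Fourier expansion.} View $f$ as a function on $P$. By Lemma \ref{lem:rational} and the normality of $E_{j+1}$, it is right invariant under $\bar E_{j+1}$. Hence
\[
f(b\exp Y)=\sum_\lambda f_\lambda(b)e^{2\pi i\lambda(Y)}\qquad(Y\in\bar\fe_j),
\]
where $\lambda$ runs over a lattice of rational functionals on $\bar\fe_j/\bar\fe_{j+1}$. The coefficient $f_0$ is the orthogonal projection of $f$ to the $E_j$-fixed functions, so it vanishes.

Let $b$ range over a fundamental domain for $\Lambda$ contained in $B$. We have $\exp(-X)b=b\exp(-\Ad(b^{-1})X)$. So $\mathsf m_f$ is the image of the measure $|f_\lambda(b)|^2db$ under the map
\[
(b,\lambda)\mapsto\xi=-2\pi\lambda\circ\Ad(b^{-1})|_{\fe_j}.
\]
Also $\sum_\lambda|\lambda|^2\int|f_\lambda(b)|^2db\le C\|f\|_1^2$. By Chebyshev's inequality and Lemma \ref{lem:body}(a), it now suffices to find $A_1$ such that
\begin{equation}\label{liouville}
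|\lambda|_\cE\ge ct|\lambda|^{-A_1}\qquad(\lambda\ne0).
\end{equation}

\emph{Step 3: reduction to a semisimple module.} Since $\bar\fe_{i+1}=[\fn,\bar\fe_i]$, there are $Y_1,\dots,Y_{j-1}$ in a fixed rational basis of $\fn$ such that $\lambda\circ\ad Y_1\cdots\ad Y_{j-1}$ is a nonzero functional on $\bar\fe_1/\bar\fe_2$. Let $\mathcal J$ be the radical of the $\mathbb Q$-algebra generated by $\Ad\Lambda$ on this space. Compose the functional with elements of a fixed basis of $\mathcal J$ for as long as the result can be kept nonzero. The process stops after boundedly many steps, as $\mathcal J$ is nilpotent.

We obtain a nonzero functional $\lambda'=\lambda\circ T$ on the semisimple $\Lambda$-module
\[
W=(\bar\fe_1/\bar\fe_2)/\mathcal J(\bar\fe_1/\bar\fe_2).
\]
Here $T$ belongs to a fixed finite subset of $\cA$, and it maps $\fe$ into $\fe_j$ and $\fe_2$ into $\fe_{j+1}$. The functional $\lambda'$ is rational with bounded denominators, and $|\lambda'|\le C|\lambda|$.

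\emph{Step 4: proof of \eqref{liouville}.} Write $a^{-1}=\gamma b'$ with $\gamma\in\Lambda$ and $b'\in B$. Then $\gamma$ is $ct$-regular. The module $W$ is a direct sum of subspaces on which $\Lambda$ acts by similarities with ratios $e^\beta$, $\beta\in\Phi\cup\{0\}$. So the unstable subspace $W^+$ of $\gamma$ is one of finitely many subspaces, and $\gamma$ expands each of its vectors by at least $ct$. The space $W^+$ has a basis of algebraic vectors, and it lies in the image of $\fe$.

Let $W'$ be the smallest rational subspace containing $W^+$. On $W/W'$ the element $\gamma$ has determinant $\pm1$ and no eigenvalue outside the unit circle. So all its eigenvalues there have modulus one. The preimage of $W'$ in $\bar\fe_1$ thus contains $\fp^h(\gamma)$. This preimage is rational, and it is a subalgebra because it contains $\bar\fe_2$. Hence it equals $\bar\fe_1$, and $W'=W$.

It follows that $\lambda'$ does not vanish on $W^+$. By Liouville's inequality, its restriction to $W^+$ has norm at least $c|\lambda|^{-A_1}$. So there is a unit vector $X\in\fe$ with $|\lambda'(\Ad(\gamma)X)|\ge ct|\lambda|^{-A_1}$. By Lemma \ref{lem:body}(b), $\Ad(\gamma)X$ is congruent modulo $\fe_2$ to some $X_1\in C\cE\cap\fe$. Then $TX_1\in C\cE\cap\fe_j$ and $\lambda(TX_1)=\lambda'(\Ad(\gamma)X)$. This proves \eqref{liouville}.
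\end{proof}

\subsection{An average that is small on all regular translates}
Call a probability measure on $P_\infty$ \emph{$\rho$-uniform} if it is the image of normalized Haar measure on $B_\infty$ under a measurable map that moves each point by at most $\rho$. Such a measure may have finite support.

\begin{lemma}\label{lem:key}
There are $C,c_0>0$ such that, for $0<\rho<1$, every $\rho$-uniform measure $\nu$ and every $\rho^{-6}$-regular $a\in P$,
\[
\|\pi(\nu)\pi(a)f\|\le C\rho^{c_0}\|f\|_1\qquad(f\in\cH_j,\ j\ge1).
\]
\end{lemma}

\begin{proof}
Let $\|f\|_1=1$ and $k=4d^2+1$, and let $\rho$ be small. Let $\phi$ be a standard smooth symmetric probability density on $P$ at scale $\sigma$, where $\sigma\ge\rho$ will be a small power of $\rho$. Then $\|\pi(\phi)f-f\|\le C\sigma$. Consider the positive operator
\[
\mathcal T=\pi(\phi)\pi(a)^{-1}\pi(\nu)^*\pi(\nu)\pi(a)\pi(\phi).
\]
By the spectral theorem,
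\begin{equation}\label{moment}
\|\pi(\nu)\pi(a)f\|\le C\sigma+\langle\mathcal Tf,f\rangle^{1/2}\le C\sigma+\langle\mathcal T^kf,f\rangle^{1/(2k)}.
\end{equation}
We have $\mathcal T^kf=\mathbb E\,\pi(w_k)f$, where
\[
w_0=1,\qquad w_i=w_{i-1}\,b_i\,(a^{-1}x_i^{-1}y_ia)\,b_i' .
\]
Here all the variables are independent, $b_i,b_i'$ have density $\phi$, and $x_i,y_i$ have law $\nu$. We show that, up to a small error, $\mathcal T^kf$ is smooth along $\cE$. The tool is integration by parts in the $b_i$, as in the Malliavin calculus.

\emph{Step 1: a determinant.} Normalize the determinant on $\fp$ so that $\cE$ has volume one. The maximum of $|\det|$ on $\cE^d$ is bounded above and below by positive constants depending only on $d$. By multilinearity it is attained at vectors $\Ad(v_l)Y_l$, $1\le l\le d$, with $v_l\in\Omega^{2d}$ and $|Y_l|=1$. Put
\[
Z_l=\Ad(w_{4dl})Y_l,\qquad D=\det(Z_1,\dots,Z_d).
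\]
As a function of $(b,b',x,y)\in P^{2k}\times P_\infty^{2k}$, $D$ is a polynomial of bounded degree in the entries of $\Ad b_i$, $\Ad b_i'$, $\Ad x_i^{-1}$ and $\Ad y_i$. So it belongs to a finite dimensional space $\mathcal P$ of analytic functions which does not depend on $a$.

On $\mathbf B=B^{\times 2k}\times B_\infty^{\times 2k}$ we have $Z_l\in C\cE$ by Lemma \ref{lem:body}(a), so $|D|\le C$. On the other hand, at points of $\mathbf B$ the increments $w_{i-1}^{-1}w_i$ can be arbitrary elements of $\Omega$. Since $v_{l-1}^{-1}v_l\in\Omega^{4d}$ (with $v_0=1$), there is a point of $\mathbf B$ at which $w_{4dl}=v_l$ for all $l$. Hence $c\le\sup_{\mathbf B}|D|\le C$.

In particular $D$ has bounded derivative near $\mathbf B$. Replacing $x_i,y_i$ by the Haar distributed points from which they came therefore changes $D$ by $O(\rho)$. As $\phi\le C\sigma^{-d}$, \eqref{remez} gives
\[
\mathbb P(|D|\le2\rho)\le C\sigma^{-2dk}\rho^\kappa=C\rho^{\kappa/2},\qquad\text{where we take }\sigma=\rho^{\kappa/(4dk)} .
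\]
Let $\zeta:\R\to[0,1]$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Put $v=\mathbb E[\zeta(D/\rho)\pi(w_k)f]$. Then $\|v\|\le1$ and $\|\mathcal T^kf-v\|\le C\rho^{\kappa/2}$.

\emph{Step 2: integration by parts.} Let $\partial_l$ denote the derivative along the flow that multiplies $b_{4dl+1}$ on the left by $\exp(zY_l)$. This flow preserves Haar measure, and $\partial_l\,\pi(w_k)f=Z_l\,\pi(w_k)f$.

Let $X\in\cE$. By Cramer's rule $DX=\sum_lD_lZ_l$, where $D_l$ is the determinant with $Z_l$ replaced by $X$. The functions $D_l$ also belong to $\mathcal P$ and are bounded on $\mathbf B$, so their derivatives are bounded there. We have
\[
Xv=\sum_l\mathbb E\Big[\zeta(D/\rho)\frac{D_l}{D}\,\partial_l\,\pi(w_k)f\Big].
\]
Integrate by parts, using $\int|\partial_l\phi|\le C/\sigma$. This gives
\begin{equation}\label{smooth}
\|Xv\|\le C(\rho^{-2}+\rho^{-1}\sigma^{-1})\le C\rho^{-2}\qquad(X\in\cE).
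\end{equation}

\emph{Step 3: conclusion.} Choose a basis $X_i$ of $\fe_j$ in $\cE\cap\fe_j$ with maximal determinant. Then $|\xi|_\cE\le\sum_i|\xi(X_i)|$. By \eqref{smooth}, the spectral projection of $v$ to $\{|\xi|_\cE>\rho^{-3}\}$ has norm $O(\rho)$. By Lemma \ref{lem:freq} with $t=\rho^{-6}$, the spectral projection of $f$ to the complementary set has norm $O(\rho^c)$. Therefore $|\langle v,f\rangle|\le C\rho^c$, and the lemma follows from \eqref{moment}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exp}]
Let $n$ be large and $\rho=n^{-q/c_0}$. Apply Proposition \ref{prop:words}(a) with $\eta=c_0/(4q)$ and lift to $P_\infty$. We obtain a $\rho$-uniform measure $\nu$ carried by elements whose images in $Q$ belong to $H_Q$ and have length $O(n^{1/4})$.

The kernels of the weights cut $P^{ab}$ into finitely many open chambers. Since $H_Q$ is dense, we can choose over the $i$-th chamber an $e$-regular element of $P$ whose image in $Q$ belongs to $H_Q$. Let $a_i$ be its $\lceil6\log(1/\rho)\rceil$-th power. Define
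\[
\Theta=\prod_i\pi(a_i)^{-1}\pi(\nu)\pi(a_i).
\]
Each factor is an average of translations by elements of $P_\infty$.

Any $g\in P$ lies over the closure of some chamber, say the $i$-th. Then $a_ixg$ is $\rho^{-6}$-regular for all $x\in P_\infty$. Applying Lemma \ref{lem:key} to the $i$-th factor gives
\[
\|\Theta\pi(g)f\|\le\sup_{x\in P_\infty}\|\pi(\nu)\pi(a_ixg)f\|\le Cn^{-q}\|f\|_1 .
\]
On $\cH^U$ the group $S$ commutes with $\Theta$, so this bound holds for all $g\in G$. By convexity, $\|\Theta\cL^lf\|\le Cn^{-q}\|f\|_1$ for every $l$.

If the first alternative of Lemma \ref{lem:nash} holds, we are done. Otherwise let $u=\cL^lf$ be as in the second. By \eqref{wordbound}, $\|\Theta u-u\|\le Cn^{1/4}n^{-1/3}\|u\|\le\|u\|/2$. Hence
\[
\|\cL^nf\|\le\|u\|\le2\|\Theta u\|\le Cn^{-q}\|f\|_1 .\qedhere
\]
\end{proof}

\section{Polynomial growth}\label{sec:poly}

In this section we prove Proposition \ref{prop:poly}. We now write $Q$ for $P/UE$ and $H_Q$ for the image of $H$ in this group. Then $G$ acts on $\cH_0$ through $S\times Q$. Proposition \ref{prop:words} and \eqref{wordbound} still apply, and $Q$ has no weights.

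\subsection{A filtration}
Put $\fa_0=\fq$ and $\fa_1=[\fq,\operatorname{rad}\fq]$. Continue with $\fa_{j+1}=[\fq,\fa_j]$ for as long as this is smaller than $\fa_j$. Then complete the sequence by a composition series of the last term as a $Q$-module. We obtain ideals $\fa_0\supset\dots\supset\fa_{\ell+1}=0$ with the following properties.
\begin{enumerate}
\item[(F1)] $Q$ preserves an inner product on each $\fa_j/\fa_{j+1}$.
\item[(F2)] $[\fa_1,\fa_j]\subset\fa_{j+1}$.
\item[(F3)] Each $\fa_j+\fq_\infty$ is a term of the lower central series of $\fq$.
\end{enumerate}
For (F1), note that $\fq/\fa_1$ is the sum of a compact and an abelian algebra, and that each later quotient is either trivial as a module or irreducible. Property (F2) follows because $\fa_1$ acts nilpotently. For (F3), $\fq_\infty$ contains the Levi factor, so $[\fq,\fq]=\fa_1+\fq_\infty$. Also $[\fq,\fa_j+\fq_\infty]=[\fq,\fa_j]+\fq_\infty$, and $\fa_j\subset\fq_\infty$ as soon as $[\fq,\fa_j]=\fa_j$.

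Choose complements $\fa_j=W_j\oplus\fa_{j+1}$ and a basis of unit vectors in each $W_j$. Let $g$ be a product of at most $n$ elements of a fixed finite subset of $Q$. By (F1), for every unit vector $X\in\fa_j$,
\begin{equation}\label{triangular}
\Ad(g^{\pm1})X=X'+X'',\qquad X'\in W_j,\ |X'|\le C,\qquad X''\in\fa_{j+1},\ |X''|\le Cn^\ell .
\end{equation}

\subsection{Smoothing operators}
Let $j\ge1$. A \emph{scale} on $\fa_j$ is a sequence $T=(T_j,\dots,T_\ell)$ with $T_j\ge1$ and $T_{i+1}\ge T_i^2$. Multiply the basis of $W_i$ by $T_i$, and list the resulting vectors in order of increasing $i$ as $\tilde X_1,\dots,\tilde X_p$. For $\varphi\in C_c^\infty(\R^p)$ put
\[
\Pi_T(\varphi)=\int\varphi(z)\,\pi\big(\exp(z_1\tilde X_1)\cdots\exp(z_p\tilde X_p)\big)\,dz .
\]

\begin{lemma}\label{lem:calculus}
Let $Y\in\fq$ be a unit vector. On smooth vectors, each of the operators $\tilde X_k\Pi_T(\varphi)$, $\Pi_T(\varphi)\tilde X_k$ and $[Y,\Pi_T(\varphi)]$ has the form $\Pi_T(\mathcal D\varphi)$. Here $\mathcal D$ is a first order differential operator with polynomial coefficients, whose degrees and sizes are bounded independently of $T$.
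\end{lemma}

\begin{proof}
Let $j\le i\le i'$. By (F2), the bracket of $W_i$ and $W_{i'}$ has components only in spaces $W_{i''}$ with $i''>i'$, and for these $T_iT_{i'}/T_{i''}\le1$. So the $\tilde X_k$ form a Malcev basis of $\fa_j$ with bounded structure constants. The matrix of $\ad Y$ in this basis is also bounded, since $\ad Y$ preserves the filtration.

By the Baker--Campbell--Hausdorff formula, left translation, right translation and conjugation are therefore generated, in the coordinates $z$, by polynomial vector fields with bounded coefficients. It remains to integrate by parts.
\end{proof}

\subsection{Proof of Proposition \ref{prop:poly}}
Let $\|f\|_r\le1$. Constants may now depend on $r$. With $A$ from Proposition \ref{prop:words}, fix an integer
\[
b>12A+12+(\ell+1)(2^\ell+1).
\]
For a large integer $t$, define scales and times by
\[
T_0=t,\qquad n_j=T_j^{\,b},\qquad T_{j+1}=n_j^{\,b}.
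\]
Choose $\psi\in C_c^\infty(\R)$ such that $\delta_0-\psi$ annihilates all polynomials of degree less than $r$. Then $\delta_0-\psi=\theta^{(r)}$ for a bounded function $\theta$ of compact support. For $1\le j\le\ell$ let $\Pi_j=\Pi_{(T_j,\dots,T_\ell)}(\psi\otimes\dots\otimes\psi)$. Put $\Pi_0=0$ and $\Pi_{\ell+1}=1$, and decompose
\[
f=\sum_{j=0}^\ell v_j,\qquad v_j=(\Pi_{j+1}-\Pi_j)f .
\]

The pieces $v_j$ have two properties. First, let $X_1,\dots,X_k$ be unit vectors with $k\le r$, of which $i$ belong to $\fa_{j+1}$. Repeated use of Lemma \ref{lem:calculus} gives
\begin{equation}\label{upper}
\|X_1\cdots X_kv_j\|\le CT_{j+1}^{-i}.
\end{equation}
Second, for $j\ge1$,
\begin{equation}\label{lower}
v_j=\sum_X(T_jX)^rw_X,\qquad\|w_X\|\le C,
\end{equation}
where $X$ runs over the basis of $W_j$. Indeed, $\Pi_j=(\prod_XI_X)\Pi_{j+1}$, where
\[
I_X=\int\psi(z)\pi(\exp zT_jX)\,dz,\qquad 1-I_X=(-T_jX)^r\int\theta(z)\pi(\exp zT_jX)\,dz .
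\]
Writing $1-\prod_XI_X$ as a telescoping sum gives \eqref{lower}.

We claim that, for all $t$ beyond a threshold independent of $f$,
\begin{equation}\label{claim}
\|\cL^{n_j}v_j\|\le t^{-r/2}\qquad(0\le j\le\ell).
\end{equation}
Since $\cL$ is a contraction, the claim gives $\|\cL^nf\|\le(\ell+1)t^{-r/2}$ for all $n\ge n_\ell=t^{b^{2\ell+1}}$. This is the proposition, with $\alpha=1/(2b^{2\ell+1})$.

Suppose that \eqref{claim} fails for some $j$, and write $n=n_j$. By Lemma \ref{lem:nash} there is $u=\cL^lv_j$ with $l<n$ such that
\[
\|u\|\ge t^{-r/2},\qquad\eps(u)\le n^{-1/3}\|u\| .
\]
This $u$ is a convex combination of vectors $\pi(s)\pi(g)v_j$, where $s\in S$ and $g\in Q$ satisfies \eqref{triangular}. Put $\Delta(x)=\|\pi(x)u-u\|/\|u\|$. Then $\Delta(xy)\le\Delta(x)+\Delta(y)$.

\emph{Step 1: derivatives of $u$.} Let $X\in\fq$ be a unit vector. We have $X^r\pi(g)=\pi(g)(\Ad(g^{-1})X)^r$. So \eqref{triangular} and \eqref{upper} give $\|X^ru\|\le CL_X^r$, where we may take
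\[
L_X=n^\ell\ \text{ for }X\in\fq,\qquad L_X=1\ \text{ for }X\in\fa_j,\qquad L_X=n^\ell/T_{j+1}\ \text{ for }X\in\fa_{j+1}.
\]
By the spectral theorem, $\|Xu\|\le\|X^ru\|^{1/r}\|u\|^{1-1/r}\le Ct^{1/2}L_X\|u\|$. Hence, for large $t$,
\begin{equation}\label{lip}
\Delta(\exp zX)\le|z|\,tL_X .
\end{equation}

\emph{Step 2: almost invariance along $\fq_\infty$.} Let $x\in Q_\infty$ be bounded. Apply Proposition \ref{prop:words}(a) with $\rho=n^{-\ell-2}$ and $\eta=1/(12(\ell+2))$. By \eqref{wordbound} and \eqref{lip},
\[
\Delta(x)\le Cn^{1/12}n^{-1/3}+C\rho\,tn^\ell\le Cn^{-1/4}.
\]

\emph{Step 3: almost invariance along $\fa_j$.} Let $x$ be a bounded element of the connected subgroup with Lie algebra $\fa_j$. By (F3) we can apply Proposition \ref{prop:words}(b), with $\rho=T_j^{-4}$. It gives $x=h\exp X\exp Z$, where $|h|\le CT_j^{4A}$, and where $X\in\fa_j$ and $Z\in\fq_\infty$ have size $O(T_j^{-4})$. By \eqref{wordbound}, \eqref{lip}, Step 2 and the choice of $b$,
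\begin{equation}\label{layer}
\Delta(x)\le C\big(T_j^{4A}n^{-1/3}+tT_j^{-4}+n^{-1/4}\big)\le CT_j^{-3}.
\end{equation}

\emph{Step 4: contradiction.} If $j=0$, then \eqref{layer} and Proposition \ref{prop:ss}(b) show that $\Delta=O(t^{-3})$ on any given compact subset of $S\times Q$. This contradicts (L1).

If $j\ge1$, consider the scale $T'$ on $\fa_j$ given by
\[
T'_j=T_j^2,\qquad T'_i=n^{(\ell+1)2^{i-j}}\quad(i>j).
\]
Let $\Theta=\Pi_{T'}(\varphi)$, where $\varphi$ is a fixed smooth probability density supported in the unit cube. Take $|z|\le1$ and a basis vector $X\in W_i$. If $i=j$, then $\Delta(\exp zT_j'X)\le CT_j^{-1}$ by \eqref{layer} and subadditivity. If $i>j$, then $\Delta(\exp zT_i'X)\le T_i'n^{\ell+1-b}\le n^{-1}$ by \eqref{lip}. Hence $\|\Theta u-u\|\le\|u\|/2$ for large $t$.

On the other hand, let $X$ be a basis vector of $W_j$. By \eqref{triangular}, the coordinates of $T_j\Ad(g)X$ in the basis rescaled by $T'$ are $O(T_j^{-1})$. So \eqref{lower} and Lemma \ref{lem:calculus} give
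\[
\|\Theta\pi(g)v_j\|\le\sum_X\big\|\Theta\,(T_j\Ad(g)X)^r\pi(g)w_X\big\|\le CT_j^{-r}.
\]
Since $S$ commutes with $\Theta$, we get $t^{-r/2}\le\|u\|\le2\|\Theta u\|\le Ct^{-r}$. This is impossible for large $t$, so \eqref{claim} holds. \qed

\section{Generic walks}\label{sec:generic}

\subsection{Proof of Theorem \ref{ThA}}
Walks and lattices lift to the universal cover, so we may assume that $G$ is simply connected. Both hypotheses of Theorem \ref{ThB} persist when $F$ is enlarged, and neither involves $\Gamma$. Let $k=\dim G^{ab}$. Suppose that $m\ge k+2$ and that $\g$ is generated by $m$ vectors $X_1,\dots,X_m$. We check that both hypotheses hold for almost every $m$-tuple. (Compare \cite{Wi} for the density of subgroups generated by random elements near the identity.)

Let $\mathcal O_l$ be the space of functions on $G$ that are polynomials of degree at most $l$ in the entries of $\Ad$. A subgroup is Zariski dense exactly when no nonzero element of any $\mathcal O_l$ vanishes on it. Along $\exp(\R X_i)$ these functions are exponential polynomials, with exponents in a fixed countable set. So, for all but countably many $z$, any of them that vanishes on $\exp(z\Z X_i)$ vanishes on $\exp(\R X_i)$. For such $z$, the elements $\exp(zX_i)$ generate a Zariski dense subgroup.

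Hence, if $(\varphi_a)$ is a basis of $\mathcal O_l$, there are words $w_b$ for which $\det(\varphi_a(w_b(g_1,\dots,g_m)))$ does not vanish identically on $G^m$. This determinant is analytic, so it is nonzero almost everywhere. Intersecting over $l$, we see that almost every tuple generates a Zariski dense subgroup.

If $k=0$ we are done. Otherwise let $v_i\in\R^k$ be the image of $g_ig_m^{-1}$. For almost every tuple, $v_1,\dots,v_k$ is a basis and $v_{k+1}=\sum\theta_iv_i$, where
\[
\dist(\mathbf n\cdot\theta,\Z)\ge c|\mathbf n|^{-k-1}\qquad(0\ne\mathbf n\in\Z^k).
\]
Let $|\chi|\ge1$, and suppose that $(\chi(v_i))_{i\le k}$ is within $c'|\chi|^{-k-1}$ of an integer vector $\mathbf n$. If $c'$ is small, then $0<|\mathbf n|\le C|\chi|$, and so $\dist(\chi(v_{k+1}),\Z)\ge c'|\chi|^{-k-1}$. Thus \eqref{dioph} holds with $\tau=k+1$. \qed

\subsection{A counterexample for two generators}
We now prove Theorem \ref{ThC}. As in the step 4 example of \cite{DDK}, all brackets of length four in two variables will vanish. We also arrange a nondegeneracy property, which produces an invariant distribution.

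Let $V=\R^4$ with basis $e_1,\dots,e_4$. Let $L_i\subset V^{\otimes i}$ be the degree $i$ part of the free Lie algebra on $V$. Define a functional on $V^{\otimes4}$ by
\[
\omega(x\otimes y\otimes z\otimes w)=\det\nolimits_{123}(x,y,z)\,w_1+\det\nolimits_{124}(x,y,z)\,w_2 ,
\]
where $\det_{abc}$ is the minor in the coordinates $a,b,c$. Since $\omega$ is alternating in its first three arguments, it vanishes on all tensors built from two vectors. Expanding the brackets gives
\begin{equation}\label{brackets}
\omega\big([[[x,y],x],z]\big)=-3\,\omega(x\otimes y\otimes z\otimes x),\qquad\omega\big([[e_1,e_2],[e_1,e_3]]\big)=-4 .
\end{equation}
Let $\g=L_1\oplus L_2\oplus L_3\oplus L_4/(L_4\cap\ker\omega)$. This is a rational nilpotent Lie algebra of step 4. Let $M=G/\Gamma$ be any associated compact nilmanifold.

\begin{lemma}\label{lem:orbit}
For almost every $(X_1,X_2)\in\g^2$, the subalgebra $\fh$ that they generate has the following property. Every coadjoint orbit which is nonzero on the degree four part of $\g$ contains a functional vanishing on $\fh$.
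\end{lemma}

\begin{proof}
Brackets of length four in $X_1,X_2$ vanish. So $\fh$ is spanned by
\[
X_1,\quad X_2;\qquad[X_1,X_2];\qquad[[X_1,X_2],X_1],\quad[[X_2,X_1],X_2].
\]
Let $y_1,\dots,y_5$ be their components of degree $1,1,2,3,3$, respectively. We claim that, for almost every pair and each $i$, the functionals $\omega([\,\cdot\,,y_a])$ on $L_{4-i}$ with $\deg y_a=i$ are linearly independent.

This condition is Zariski open, so it suffices to check it at $(X_1,X_2)=(e_1,e_2)$. Test the functionals on $[[e_2,e_4],e_2]$ and $[[e_1,e_3],e_1]$ when $i=1$, on $[e_1,e_3]$ when $i=2$, and on $e_3$ and $e_4$ when $i=3$. By \eqref{brackets}, the resulting matrices are diagonal and invertible.

Now let $\lambda$ be a point of the orbit. In degree four it is a nonzero multiple of $\omega$. Replace $\lambda$ by $\lambda\circ\Ad(\exp Y)$ with $Y\in L_{4-i}$. This adds $\lambda([Y,y_a])$ to its value on each listed bracket of length $i$, and it does not change its values on longer brackets. Doing this for $i=3,2,1$ in turn, we can make all five values zero.
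\end{proof}

\begin{proof}[Proof of Theorem \ref{ThC}]
Let $g_i=\exp X_i$, with $X_1,X_2$ as in Lemma \ref{lem:orbit}, and let $H=\exp\fh$. We use Kirillov theory \cite{CG}. The space $L^2(M)$ is a direct sum of irreducible representations. Choose one on which the degree four part of $\g$ acts nontrivially. By Lemma \ref{lem:orbit}, it is induced from the character $e^{2\pi i\lambda\circ\log}$ of a polarizing subgroup $D$, with $\lambda|_\fh=0$.

The smooth vectors of this representation are the Schwartz sections over $G/D$. The inducing character is trivial on $H\cap D$, and $H/(H\cap D)$ is a closed, polynomially embedded submanifold of $G/D$. So the standard orbital integral
\[
\varphi\mapsto\int_{H/(H\cap D)}\varphi
\]
is a nonzero continuous $H$-invariant functional on smooth vectors. Compose it with the orthogonal projection from $L^2(M)$. We obtain a nonzero $H$-invariant distribution $\mathcal D$ on $M$ with $\mathcal D(1)=0$.

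Choose $k$ with $|\mathcal D(\cdot)|\le C\|\cdot\|_k$, and a smooth zero mean function $f$ with $\mathcal D(f)=1$. If $g$ is a product of $n$ steps of the walk, then $\|\Ad g^{\pm1}\|\le Cn^3$. So $\|\cL^nf\|_{2k}\le Cn^{6k}$. By Sobolev interpolation,
\[
1=\mathcal D(\cL^nf)\le C\|\cL^nf\|^{1/2}\|\cL^nf\|_{2k}^{1/2}\le Cn^{3k}\|\cL^nf\|^{1/2}.
\]
Thus $\|\cL^nf\|\ge cn^{-6k}$. If the walk is symmetric, then $\langle\cL^{2n}f,f\rangle=\|\cL^nf\|^2$, so it is not rapid mixing.
\end{proof}

We do not know whether $m_G$ in Theorem \ref{ThA} can be bounded independently of $G$.

\appendix
\section{Central Limit Theorem}\label{AppCLT}

\begin{corollary}
Suppose that the walk $(x_n)$ satisfies \eqref{main} and that $x_0$ has law $\mu$. Let $f$ be a real function of zero mean with $\|f\|_r<\infty$ for some $r>1/\alpha$. Then $n^{-1/2}\sum_{l<n}f(x_l)$ converges in law to a centered, possibly degenerate, Gaussian variable.
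\end{corollary}

\begin{proof}
This is the argument of Gordin and Lif\v sic \cite{GL}. By \eqref{main}, $\cL^n\to0$ strongly on $\cH$, so the stationary chain is ergodic. The series $u=\sum_{n\ge0}\cL^nf$ converges in $L^2$, and $f=u-\cL u$. Hence
\[
\sum_{l<n}f(x_l)=\sum_{l=1}^n\big(u(x_l)-\cL u(x_{l-1})\big)+u(x_0)-u(x_n).
\]
The terms of the sum on the right are stationary, ergodic, square integrable martingale differences. The last two terms are bounded in $L^2$. The martingale Central Limit Theorem therefore applies.
\end{proof}

\end{document}
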